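\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\vol}{\mathsf{v}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

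\begin{document}
\title{The Aleksandrov--Krylov inequality for kinetic Fokker-Planck equations and H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Aleksandrov--Bakelman--Pucci--Krylov maximum principle, in determinant form, for Kolmogorov operators and, more generally, for non-divergence operators built on smooth H\"ormander vector fields with drift. The matrix of the coefficients is only measurable and non-negative, and neither the exponent nor the constant depends on it. We also prove Krylov's estimate for the associated degenerate It\^o processes and a compensated integrability theorem for the adjoint equation. The proof is an induction on scales, in which each piece of an adjoint solution is renormalized by an automorphism of the free nilpotent model.
\end{abstract}

\section{Introduction}

In this paper we show that the maximum principle of Aleksandrov and Krylov holds for kinetic Fokker-Planck equations in its classical form: the diffusion matrix enters only through its determinant, and no ellipticity is required.

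Fix $1\le d\le N$ and a constant $N\times N$ matrix $B$. On $\R\times\R^N$, with variables $(t,x)$, we take the vector fields
\begin{equation}\label{fields}
 \partial_{x_1},\dots,\partial_{x_d}\qquad\text{and}\qquad Y:=Bx\cdot\nabla_x+\partial_t,
\end{equation}
and suppose that they satisfy H\"ormander's rank condition. We write $\nabla_d=(\partial_{x_1},\dots,\partial_{x_d})$ and study
\begin{equation}\label{Ka}
 \cK_a u:=\sum_{i,j=1}^d a_{ij}\partial_{x_ix_j}u-Yu,
\end{equation}
where $a=a(t,x)$ is measurable, symmetric and non-negative. The model case is $x=(v,y)\in\R^d\times\R^d$ and $Y=\partial_t+v\cdot\nabla_y$. It corresponds to the Langevin system
\begin{equation}\label{Lang}
 dV_t=b_t\,dt+\sigma_t\,dW_t,\qquad dP_t=V_t\,dt .
\end{equation}

When $d=N$ and $B=0$, Krylov \cite{Kr76} and Tso \cite{Tso}, extending the elliptic estimate of Aleksandrov \cite{Al}, bounded the maximum of $u$ by its boundary values and the $L^{d+1}$ norm of $(\det a)^{-1/(d+1)}\cK_au$. The constant does not depend on $a$. This inequality underlies the Krylov--Safonov theory and the theory of controlled diffusions \cite{Kr80}. Its proof applies the area formula to the gradient map, and therefore needs the full Hessian. For $d<N$ the equation controls only a $d\times d$ block, and the absence of a substitute has long been recognized as the main obstacle for \eqref{Ka}: see \cite{AT,Si}. The same difficulty arises in Carnot groups \cite{DGN}. The estimates known for convex functions on the Heisenberg group involve either the vertical derivative \cite{GM,GT} or the measure of a normal mapping \cite{BCK}, and not the horizontal determinant alone.

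There has been decisive progress on the kinetic problem in 2026. Hao and Zhang \cite{HZ} proved a Krylov estimate and the Harnack inequality for the Langevin operator with uniformly elliptic measurable coefficients. Kinetic Aleksandrov estimates are the subject of \cite{LMM,LMMNSZ}, and the stationary one-dimensional case is treated in \cite{Zhu}. These are the works closest to ours. To our knowledge they all rely on uniform ellipticity, and no estimate was available in which both the exponent and the constant are independent of $a$.

We work in the intrinsic Sobolev spaces of Pascucci and Pesce \cite{PP}. Of a function $u\in W^{2,p}_{B,\rm loc}$ we only use that $u$, $\nabla_du$, $\nabla_d^2u$ and $Yu$ belong to $L^p_{\rm loc}$.

\begin{theorem}[\bf Kinetic Aleksandrov--Krylov inequality]\label{main1}
There is $p_0<\infty$, depending only on $N$, with the following property. Let $p_0\le p<\infty$ and let $\Omega\subset\R^{N+1}$ be bounded and open. Let $a\ge0$ and $b$ be measurable, with $|b|\le\Lambda$, and let $0\le f\in L^p(\Omega)$. If $u\in W^{2,p}_{B,\rm loc}(\Omega)\cap C(\overline\Omega)$ satisfies
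\begin{equation}\label{sub}
 \cK_au+b\cdot\nabla_du\ge-(\det a)^{\frac1{d+1}}f\qquad\text{a.e. in }\Omega,
\end{equation}
then
\[
 u(t,x)\le\sup_{\partial\Omega\cap\{t'\le t\}}u+C\|f\|_{L^p(\Omega)},\qquad (t,x)\in\Omega .
\]
The constant $C$ depends only on $d$, $B$, $\Omega$, $\Lambda$ and $p$.
\end{theorem}

What we actually prove is an inequality without coefficients:
\begin{equation}\label{free}
 \sup_\Omega u\le\sup_{\partial\Omega}u+C\Big\|\big(Yu\,\det(-\nabla_d^2u)\big)^{\frac1{d+1}}\Big\|_{L^p(\{Yu>0,\ \nabla^2_du<0\})}.
\end{equation}
It is a nonlinear sharpening, for large $p$, of the embedding $W^{2,p}_B\subseteq L^\infty$ in \cite{PP}.

The special form of \eqref{fields} plays no role. Let $X_0,X_1,\dots,X_d$ be smooth vector fields on an open set $O\subseteq\R^n$; the case $X_0=0$ is allowed. We give weight two to $X_0$ and weight one to the others. \emph{H\"ormander's condition of step $s\ge2$} means that the fields and their commutators of weight at most $s$ span $\R^n$ at every point. Let $\Sy$ be the space of symmetric matrices $\diag(a_0,a)$, with $a_0\in\R$ and $a$ of size $d\times d$. We set $\nabla_Xu=(X_1u,\dots,X_du)$ and
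\[
 \nabla_X^2u=\big(\tfrac12(X_iX_j+X_jX_i)u\big)_{1\le i,j\le d},\qquad \cH u=\diag(X_0u,\nabla^2_Xu).
\]
For $P\in\Sy$ we put $\Phi(P)=(\det P)^{1/(d+1)}$ if $P\ge0$, and $\Phi(P)=0$ otherwise. For every matrix $P$ of size $d+1$ we write $\av{P}=\tr P/(d+1)$. Being homogeneous of degree one, $\Phi$ also acts on measures (see Appendix \ref{app}).

\begin{definition}
A triple $\bU=(U,b,\nu)$ of finite measures on $O$, with values in $\{P\in\Sy:P\ge0\}$, $\R^d$ and $\R$ respectively, is \emph{admissible} if
\begin{equation}\label{adm}
 \int\tr(\cH\phi\,dU)+\int\nabla_X\phi\cdot db+\int\phi\,d\nu=0,\qquad\phi\in C_c^\infty(O).
\end{equation}
We write $\|\bU\|=\av{U}(O)+|b|(O)+|\nu|(O)$.
\end{definition}

\begin{theorem}[\bf H\"ormander vector fields]\label{main2}
Assume H\"ormander's condition of step $s$. There is $p_0\in(1,\infty)$, depending only on $d$ and $s$, such that the following hold for $p_0\le p<\infty$ and every compact set $K\subset O$.
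\begin{itemize}
\item[i)] If $\bU$ is admissible, then $\Phi(U)$ is absolutely continuous and
\[
 \|\Phi(U)\|_{L^{p/(p-1)}(K)}\le C\|\bU\|.
\]
\item[ii)] Let $\tau$ be a finite stopping time and $(x_t)_{t\le\tau}$ a continuous adapted process in $O$. Let $A_t\ge0$ and $b_t$ be progressively measurable, with values in $\Sy$ and $\R^d$. Suppose that
\[
 \phi(x_{t\wedge\tau})-\int_0^{t\wedge\tau}\big(\tr(A_r\cH\phi(x_r))+b_r\cdot\nabla_X\phi(x_r)\big)dr
\]
is a local martingale for every $\phi\in C_c^\infty(O)$. Then, for every Borel function $f\ge0$ vanishing outside $K$,
\[
 \E\int_0^\tau\Phi(A_t)f(x_t)\,dt\le C\Big(1+\E\int_0^\tau(\tr A_t+|b_t|)\,dt\Big)\|f\|_{L^p}.
\]
\item[iii)] Let $\Omega\subset K$ be open, and suppose that $\cH\psi\ge I$ for some bounded $\psi\in C^2(\Omega)$. Then, for $u\in C^2(\Omega)\cap C(\overline\Omega)$,
\[
 \sup_\Omega u\le\sup_{\partial\Omega}u+C\|\Phi(-\cH u)\|_{L^p(\Omega)}.
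\]
\item[iv)] Let $X_0=0$, let $\Omega\subset K$ be open, and suppose that $\nabla_X^2\psi\ge I$ for some bounded $\psi\in C^2(\Omega)$. Then, for $u\in C^2(\Omega)\cap C(\overline\Omega)$,
\[
 \sup_\Omega u\le\sup_{\partial\Omega}u+C\big\|\det(-\nabla_X^2u)^{1/d}\big\|_{L^p(\{\nabla_X^2u<0\})}.
\]
\end{itemize}
The constant $C$ depends only on the vector fields, $K$ and $p$, and in iii) and iv) on $\osc\psi$.
\end{theorem}

In a Carnot group, iv) applies to every bounded open set, with $\psi$ the squared norm of the first-layer coordinates. Hence $\sum a_{ij}X_iX_ju\ge-(\det a)^{1/d}f$, with $a>0$ and $f\ge0$, implies $\sup_\Omega u\le\sup_{\partial\Omega}u+C\|f\|_p$. Part ii) applies to \eqref{Lang} with an arbitrary adapted $\sigma$ and gives Krylov's estimate for $(t,V_t,P_t)$, with the weight $(\det\sigma_t\sigma_t^*)^{1/(d+1)}$. Part i) is a hypoelliptic analogue of Serre's compensated integrability \cite{Se}. We do not determine the best exponent: the value of $p_0$ given by the proof is very large. Remark \ref{lower} shows that the Euclidean value $N+1$ is in general impossible.

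Everything follows from i), which is proved as follows. We cut $U$ into Whitney pieces on the set where its density is large. These pieces cannot all have averages close to multiples of the identity, so the inequality $\Phi(P)\le\av{P}$ is strict on average, by a universal amount. We then rescale each piece by the linear change of $X_0,\dots,X_d$ that makes its average nearly isotropic. Its mass becomes almost exactly $\Phi$ of its integral, and the argument can be repeated with a fixed gain at each step.

Several ingredients come from elsewhere. That a measure under a differential constraint cannot concentrate along a fixed non-degenerate direction is the mechanism of De Philippis and Rindler \cite{DR}; quantitative Euclidean versions for narrow cones are in \cite{DPR,GRS}. Affine renormalization at every scale is familiar from Caffarelli's work on the Monge--Amp\`ere equation \cite{Ca}. The linear changes we need become automorphisms after the lifting of Rothschild and Stein \cite{RS}.

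\medskip
The paper is organized as follows. Section \ref{prelim} recalls the model group and reduces the problem to free vector fields. Section \ref{resc} shows that their geometry is uniform under anisotropic rescalings. In Section \ref{test} we construct a test function, which is used in Section \ref{gapsec} to obtain the gain. Section \ref{iter} contains the proof of Theorem \ref{main2}-i). In Section \ref{maxp} we deduce the other statements and a local bound for degenerate equations. The Appendix lists the properties of $\Phi$ that we use.

\medskip
We denote by $|\cdot|$ the Euclidean norm, the operator norm and the total variation. In Sections \ref{resc}--\ref{iter}, the constants hidden in $\lesssim$ and $O(\cdot)$ depend only on $d$ and $s$, unless otherwise stated.

\section{Preliminaries}\label{prelim}

\subsection{The model group}

Let $\fg=\fg_1\oplus\dots\oplus\fg_s$ be the free Lie algebra on generators $e_0,e_1,\dots,e_d$, of weights $2,1,\dots,1$, modulo the terms of weight greater than $s$. We fix a Euclidean norm on $\fg$ and regard $\fg$ as a group under the Campbell--Hausdorff product $\circ$. The inverse of $\xi$ is $-\xi$, and $d\xi$ is a Haar measure. The dilation $D_r$ acts on $\fg_w$ as multiplication by $r^w$. We set
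\[
 Q=\sum_ww\dim\fg_w\ge3,\qquad\|\xi\|=\max_w|\xi_w|^{1/w},\qquad\cB_r=\{\|\xi\|<r\},
\]
and fix $\kappa\ge2$ such that $\|\xi\circ\zeta\|\le\kappa/2$ whenever $\|\xi\|,\|\zeta\|\le1$.

Let $Z_\zeta$ be the left-invariant vector field generated by $\zeta\in\fg$, and let $\cH^Z$ be the operator $\cH$ built on $Z_{e_0},\dots,Z_{e_d}$. The operator $\mathcal L=\tr\cH^Z$ is left-invariant and homogeneous of degree $2<Q$, and it is hypoelliptic together with its transpose. By \cite[Theorem 2.1]{Fo} there is a function $\Gamma$, smooth away from the origin and homogeneous of degree $2-Q$, such that $\mathcal L\Gamma=\delta_0$.

Let $\mathcal G$ be the group of the matrices $g=\diag(g_0,S)$ with $g_0>0$ and $S\in GL(d)$. Since $\fg$ is free, the assignment
\[
 e_0\mapsto g_0^2e_0,\qquad e_i\mapsto\sum_{j=1}^dS_{ji}e_j\quad(1\le i\le d)
\]
extends to an automorphism $\Psi_g$ of $\fg$. We have $\Psi_{gh}=\Psi_g\Psi_h$ and $\Psi_{rI}=D_r$. Moreover, $\Psi_g$ acts on $\fg_w$ by homogeneous polynomials of degree $w$ in the entries of $g$.

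\subsection{Lifting and approximation}

Let $\zeta\mapsto X_\zeta$ be the linear map that sends $e_i$ to $X_i$, and each commutator of weight at most $s$ to the corresponding commutator of vector fields. The fields are called \emph{free} if $\zeta\mapsto X_\zeta(x)$ is an isomorphism from $\fg$ onto $\R^n$ for every $x$. The next result is due to Rothschild and Stein \cite{RS}. A complete proof in the presence of a drift is in \cite[Chapter 10]{BB}.

\begin{theorem}[\bf Lifting and approximation]\label{RSthm}\hfill
\begin{itemize}
\item[i)] Assume H\"ormander's condition of step $s$ and let $\bar x\in O$. In a neighbourhood $\widetilde O$ of $(\bar x,0)$ in some $\R^n\times\R^l$ there are smooth free vector fields of the form $\widetilde X_i=X_i+\sum_k\lambda_{ik}(x,y)\partial_{y_k}$, $0\le i\le d$.
\item[ii)] Let the $X_i$ be free and let $K'\subset O$ be compact. There are $r_0,C>0$ such that, for $y\in K'$, the map $E_y(\xi)=\exp(X_\xi)(y)$ is a diffeomorphism of $\cB_{r_0}$ onto its image, and
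\begin{equation}\label{approx}
 \big\|(E_y\circ D_r)^*X_{D_r\zeta}-Z_\zeta\big\|_{C^1(\cB_1)}\le Cr|\zeta|,\qquad0<r\le r_0,\ \zeta\in\fg .
\end{equation}
\end{itemize}
\end{theorem}

The usual formulation of ii) is that $E_y^*X_i-Z_{e_i}$ has local degree smaller than the weight of $X_i$. After dilation, this gives \eqref{approx} for the generators in every $C^k$ norm, and then for all $\zeta$ by taking commutators.

\subsection{Localization}

Write $U=\diag(\mu,M)$ and let $0\le\chi\in C_c^\infty(O)$. Testing \eqref{adm} with $\chi\phi$, we see that
\begin{equation}\label{loc}
 \big(\chi U,\ \ \chi b+2M\nabla_X\chi,\ \ \chi\nu+\nabla_X\chi\cdot b+\tr(\cH\chi\,U)\big)
\end{equation}
is admissible.

Admissible triples can also be lifted. With the notation of Theorem \ref{RSthm}-i), for $\chi\in C_c^\infty(\widetilde O)$ and $\phi$ smooth, an integration by parts in $y$ gives
\[
 X_i\int\chi\phi\,dy=\int\big(\chi\widetilde X_i\phi+\chi_i\phi\big)dy,\qquad\chi_i:=X_i\chi+\sum_k\partial_{y_k}(\lambda_{ik}\chi).
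\]
Take $\chi\ge0$ equal to one near $(\bar x,0)$, test \eqref{adm} with $\int\chi\ph\,dy$, and apply this identity once to the first order terms and twice to the second order ones. It follows that $\chi\,(U\otimes dy)$ is the first component of an admissible triple for the fields $\widetilde X_i$. This triple is supported in the support of $\chi$ and has norm at most $C\|\bU\|$. Also, $\Phi(\chi\,(U\otimes dy))=\chi\,(\Phi(U)\otimes dy)$. By a covering argument, it is therefore enough to prove Theorem \ref{main2}-i) under the following hypothesis, which is in force throughout Sections \ref{resc}--\ref{iter}.

\begin{assumption}[\bf Free vector fields]\label{ass}
The fields $X_0,\dots,X_d$ are free, and all triples are supported in a fixed compact set $K\subset O$.
\end{assumption}

We also fix a compact neighbourhood $K'$ of $K$ in $O$.

\section{Anisotropic rescaling}\label{resc}

For $g=\diag(g_0,S)\in\mathcal G$ we define
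\[
 X^g_\zeta=X_{\Psi_g\zeta},\qquad E^g_y=E_y\circ\Psi_g,\qquad\eps(g)=|g|^{s+1}|g^{-1}|^s .
\]
The fields $X^g_i=X^g_{e_i}$ are again free. The corresponding operators are $\cH^g\phi=g^T(\cH\phi)g$ and $\nabla^g\phi=S^T\nabla_X\phi$. Note that
\begin{equation}\label{epsg}
 |g|\le\eps(g),\qquad\eps(rg)=r\eps(g),\qquad\eps(gh)\le\eps(g)\eps(h).
\end{equation}
Let $\vol^g$ be the smooth measure for which the isomorphisms $\zeta\mapsto X_\zeta^g(x)$ preserve volume. Then
\begin{equation}\label{volg}
 \vol^{gh}=|\det\Psi_h|^{-1}\vol^g,\qquad\vol^{rg}=r^{-Q}\vol^g .
\end{equation}

\begin{lemma}\label{chart}
There are $c_*,C_*>0$, depending on the vector fields and on $K'$, such that the following holds. If $\eps(g)\le c_*$ and $y\in K'$, then $E^g_y$ is a diffeomorphism of $\cB_\kappa$ onto its image, and
\[
 \big\|(E_y^g)^*X^g_\zeta-Z_\zeta\big\|_{C^1(\cB_\kappa)}\le C_*\eps(g)|\zeta| .
\]
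\end{lemma}

\begin{proof}
We have $\|\Psi_g\xi\|\lesssim|g|\,\|\xi\|$. Hence we can write $g=rh$, with $|g|\le r\lesssim|g|$ and $\Psi_h(\cB_\kappa)\subset\cB_1$. Then $|\Psi_h|\lesssim1$ and $|\Psi_h^{-1}|\lesssim(|g||g^{-1}|)^s$. Since $\Psi_h$ is an automorphism,
\[
 (E^g_y)^*X_\zeta^g-Z_\zeta=\Psi_h^*\big((E_y\circ D_r)^*X_{D_r\Psi_h\zeta}-Z_{\Psi_h\zeta}\big).
\]
By \eqref{approx}, the $C^1(\cB_\kappa)$ norm of the right-hand side is at most $Cr|\Psi_h^{-1}||\zeta|\le C_*\eps(g)|\zeta|$.
\end{proof}

Let $\eta>0$ be small; it will be fixed in Proposition \ref{gap}, in terms of $d$ and $s$ only. Let $R$ be a constant, depending only on $d$ and $s$, that exceeds all the radii used below. We choose $\eps_0>0$ with $R\eps_0\le c_*$ and $C_*\eps_0\le\eta$, and we call $g$ \emph{flat} if $\eps(g)\le\eps_0$. By \eqref{epsg}, if $g$ is flat and $r\le R$, then Lemma \ref{chart} applies to $rg$ with error $\eta r|\zeta|$.

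For flat $g$ we set
\[
 \xi(y,x)=(E^g_y)^{-1}(x),\qquad\varrho(y,x)=\|\xi(y,x)\|,\qquad\cB(y,r)=E_y^g(\cB_r),
\]
with $\varrho=+\infty$ where $\xi$ is not defined. We have $\xi(x,y)=-\xi(y,x)$. The balls $\cB(y,R)$ have Euclidean diameter at most a fixed multiple of $|g|$. So, after decreasing $\eps_0$, all the points considered below lie in $K'$. For $F\in C_c^\infty(\cB_1)$ we write
\[
 F_r(x,y)=F\big(D_{1/r}\xi(y,x)\big),
\]
extended by zero.

\begin{lemma}\label{geom}
Let $g$ be flat, with $\eta$ small enough, and let $0<r\le R$.
\begin{itemize}
\item[i)] If $\varrho(x,y)<r$ and $\varrho(y,z)<r$, then $\varrho(x,z)<\kappa r$.
\item[ii)] We have $r^Q\lesssim\vol^g(\cB(y,r))\lesssim r^Q$. The integral of $F_r$ with respect to $\vol^g$, in either variable, equals $r^Q\big(\int F\,d\xi+O(\eta r)\big)$.
\item[iii)] We have $r|\nabla^g_xF_r|\lesssim1$ and $r^2\cH^g_xF_r=(\cH^ZF)_r+O(\eta r)\one_{\{\varrho<r\}}$.
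\item[iv)] We have $|F_r(x,y)-F_r(x',y)|+|F_r(y,x)-F_r(y,x')|\lesssim\varrho(x,x')/r$.
\end{itemize}
The constants depend only on $d$, $s$ and $F$.
\end{lemma}

\begin{proof}
In the chart $E^{rg}_y$, the function $F_r(\cdot,y)$ becomes $F$, and $X_\zeta^{rg}$ becomes $Z_\zeta+O(\eta r|\zeta|)$ in $C^1$. Consequently $\vol^{rg}$ becomes $(1+O(\eta r))d\xi$. This gives ii) and iii); to exchange the two variables, replace $F(\xi)$ by $F(-\xi)$.

For i), use the chart $E^{rg}_x$. The point $y$ has a coordinate $\xi\in\cB_1$, and $z$ is reached from $y$ by following $X^{rg}_\zeta$ for unit time, for some $\zeta\in\cB_1$. By Gronwall's lemma, this curve stays within $O(\eta)$ of the curve $t\mapsto\xi\circ(t\zeta)$, hence in $\cB_\kappa$.

For iv), we may assume $\varrho(x,x')<r$. Then $x'=\exp(X_\zeta^{rg})(x)$ with $|\zeta|\lesssim\|\zeta\|=\varrho(x,x')/r$, and $|X^{rg}_\zeta F_r(\cdot,y)|\lesssim|\zeta|$.
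\end{proof}

We say that a triple is \emph{$g$-admissible} if it is admissible for the fields $X^g_i$. If $(U,b,\nu)$ is $g$-admissible and $h=\diag(h_0,S)\in\mathcal G$, then
\begin{equation}\label{change}
 \big(h^{-1}U(h^{-1})^T,\ S^{-1}b,\ \nu\big)\quad\text{is $gh$-admissible.}
\end{equation}

\section{A test function}\label{test}

In this section and the next one, $g$ is a fixed flat element and we write $\vol=\vol^g$. We construct a function for which $\tr\cH^gu$ is close to the indicator of a given open set, while $\cH^gu$ is nearly constant on small interior balls.

\begin{proposition}\label{barrier}
Let $\Sigma$ be an open set, contained in the union of the balls $\cB(x,1)$ that meet $K$. For each $J\in\mathbb N$ there are $u_J\in C_c^\infty(O)$ and a continuous function $H_J:O\to\Sy$ such that, uniformly in $J$:
\begin{itemize}
\item[i)] $|u_J|+|\nabla^gu_J|\lesssim1$ and $|\cH^gu_J-H_J|\lesssim\eta$;
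\item[ii)] $\int|H_J|^2d\vol\lesssim\vol(\Sigma)$;
\item[iii)] if $\cB(x_0,\delta)\subset\Sigma$, with $\delta\le1$, and $\theta\le1/\kappa$, then
\[
 |H_J(x)-H_J(x_0)|\lesssim\theta+\eta,\qquad x\in\cB(x_0,\theta\delta);
\]
\item[iv)] $|\tr H_J|\lesssim1$, and $\liminf_{J\to\infty}\tr H_J\ge1-C_0\vol(\Sigma)$ on $\Sigma$, where $C_0=C_0(d,s)$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\vartheta\in C_c^\infty(\cB_1)$ equal to one near the origin, and set
\[
 \varphi=\delta_0-\mathcal L(\vartheta\Gamma),\qquad G=(\vartheta-\vartheta\circ D_2)\Gamma,\qquad k=\cH^ZG .
\]
These functions are smooth and compactly supported in $\cB_1$. Left-invariant fields are divergence free, so $\int\varphi=1$ and $\int k=0$. By the homogeneity of $\Gamma$,
\begin{equation}\label{tele}
 \tr k=\mathcal LG=2^Q\varphi\circ D_2-\varphi .
\end{equation}
Let $k^j=2^{jQ}k_{2^{-j}}$ and $T_jf(x)=\int k^j(x,y)f(y)\,d\vol(y)$. We define
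\[
 u_J(x)=\sum_{j=0}^{J-1}2^{j(Q-2)}\int_\Sigma G_{2^{-j}}(x,y)\,d\vol(y),\qquad H_J=\sum_{j=0}^{J-1}T_j\one_\Sigma .
\]
Property i) follows by summing the bounds of Lemma \ref{geom}-ii) and iii) over $j$. By the same lemma, $k^j$ vanishes where $\varrho\ge2^{-j}$ and satisfies
\begin{equation}\label{ker}
\begin{gathered}
 |k^j|\lesssim2^{jQ},\qquad\Big|\int k^j(x,y)\,d\vol(y)\Big|\lesssim\eta2^{-j},\\
 |k^j(x,y)-k^j(x',y)|\lesssim2^{j(Q+1)}\varrho(x,x'),
\end{gathered}
\end{equation}
together with the bounds obtained by exchanging the two variables.

To prove ii), fix a cut-off $\chi_0$, supported in the interior of $K'$ and equal to one near $K$. After decreasing $\eps_0$, we have $\chi_0=1$ on $\Sigma$, and $|\chi_0(y)-\chi_0(y')|\le\varrho(y,y')$. Replace $k^j(x,y)$ by $k^j(x,y)\chi_0(y)$. This does not change $T_j\one_\Sigma$, and now \eqref{ker} holds on all of $O$, with $2^{-j}$ in place of $\eta2^{-j}$. We argue on each matrix entry. For $i\le j$, the kernel of $T_i^*T_j$ is
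\[
 \int\big(k^i(z,x)-k^i(y,x)\big)k^j(z,y)\,d\vol(z)+k^i(y,x)\int k^j(z,y)\,d\vol(z).
\]
It is bounded by a multiple of $2^{i-j}2^{iQ}\one_{\{\varrho(x,y)<\kappa2^{-i}\}}$. Schur's test gives $\|T_i^*T_j\|\lesssim2^{i-j}$ on $L^2(\vol)$, and the same argument applies to $T_iT_j^*$. By the Cotlar--Stein lemma, the sums $\sum_{j<J}T_j$ are uniformly bounded on $L^2(\vol)$. This proves ii).

For iii), let $x\in\cB(x_0,\theta\delta)$. If $2^{-j}\le\delta/\kappa$, then $\cB(x,2^{-j})\subset\Sigma$, and so $|T_j\one_\Sigma(x)|\lesssim\eta2^{-j}$; the same holds at $x_0$. If $2^{-j}>\delta/\kappa$, we use instead
\[
 |T_j\one_\Sigma(x)-T_j\one_\Sigma(x_0)|\lesssim2^j\theta\delta .
\]
Summing over $j$ gives iii).

Finally, by \eqref{tele},
\[
 \tr H_J(x)=2^{JQ}\int_\Sigma\varphi_{2^{-J}}(x,y)\,d\vol(y)-\int_\Sigma\varphi_1(x,y)\,d\vol(y).
\]
Both terms are bounded. For $x\in\Sigma$ the first one tends to $1$, by Lemma \ref{geom}-ii), and the second one is $O(\vol(\Sigma))$.
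\end{proof}

\section{A gap estimate}\label{gapsec}

Let $\bU=(U,b,\nu)$ be $g$-admissible with $\|\bU\|\le1$, and set $m=\av U+|b|+|\nu|$. For $\lambda_0>1$, let $\Sigma$ be the union of all the balls $\cB=\cB(x,r)$, with $r\le1$, such that $m(\cB)>\lambda_0\vol(\cB)$. Vitali's covering lemma gives $\vol(\Sigma)\lesssim1/\lambda_0$. We fix $\lambda_0=\lambda_0(d,s)$ so large that $C_0\vol(\Sigma)\le1/4$ and that $\Sigma$ contains no ball of radius $1/2$.

Every compact subset of $\Sigma^c$ can be covered, with bounded overlap, by arbitrarily small balls centred in it. For these balls $m(\cB)\le\lambda_0\vol(\cB)$. Therefore
\begin{equation}\label{out}
 \one_{\Sigma^c}\,m\lesssim\vol .
\end{equation}

\begin{lemma}[\bf Whitney decomposition]\label{whit}
Let $0<\theta\le\kappa^{-2}$. There are balls $\cB^j=\cB(x_j,r_j)$ and functions $0\le\chi_j\in C_c^\infty(\cB^j)$ such that $r_j\le\theta$, $\cB(x_j,r_j/\theta)\subset\Sigma$, and
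\begin{gather*}
 \sum_j\chi_j=\one_\Sigma,\qquad\sum_j\one_{\cB^j}\le N_0,\qquad r_j|\nabla^g\chi_j|+r_j^2|\cH^g\chi_j|\lesssim1,\\
 m(\cB^j)\lesssim\theta^{-Q}\vol(\cB^j).
\end{gather*}
Neither $N_0=N_0(d,s)$ nor the implicit constants depend on $\theta$.
\end{lemma}

\begin{proof}
For $x\in\Sigma$ let $\delta(x)=\sup\{r\le1:\cB(x,r)\subset\Sigma\}$, so that $0<\delta(x)\le1/2$. By Lemma \ref{geom}-i), if $\cB(x,\theta\delta(x))$ meets $\cB(x',\theta\delta(x'))$, then $\delta(x)/\delta(x')\in[1/\kappa,\kappa]$. For a small $c=c(\kappa)$, Vitali's lemma provides points $x_j$ with the following property: setting $r_j=\theta\delta(x_j)$, the balls $\cB(x_j,cr_j)$ are disjoint and the balls $\cB(x_j,r_j/2)$ cover $\Sigma$. Comparing volumes shows that each $\cB^j$ meets at most $N_0$ balls of the family.

Take $0\le F\in C_c^\infty(\cB_1)$ equal to one on $\cB_{1/2}$, and let
\[
 \chi_j=F_{r_j}(\cdot,x_j)\Big/\sum_iF_{r_i}(\cdot,x_i).
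\]
The bounds on the derivatives follow from Lemma \ref{geom}-iii). Finally, $\cB(x_j,2\delta(x_j))$ is not contained in $\Sigma$. Hence its $m$-measure is at most $\lambda_0$ times its volume, which gives the last inequality.
\end{proof}

\begin{proposition}[\bf Gap]\label{gap}
One can choose $\eta,\theta,\gamma\in(0,1)$, depending only on $d$ and $s$, so that the matrices $P_j=\int\chi_j\,dU$ satisfy
\[
 \sum_j\Phi(P_j)\le1-\gamma .
\]
\end{proposition}

\begin{proof}
Let $\Delta=1-\sum_j\Phi(P_j)$. Since $\Phi(P_j)\le\av{P_j}$ and $\|\bU\|\le1$, we have $0\le\Delta\le1$, $1-\Delta\le\sum_j\av{P_j}\le1$, and
\begin{equation}\label{deficit}
 \av U(\Sigma^c)+|b|(O)+|\nu|(O)+\sum_j\big(\av{P_j}-\Phi(P_j)\big)\le\Delta .
\end{equation}
Let $u_J$ and $H=H_J$ be given by Proposition \ref{barrier}. Testing the equation with $u_J$ and using Proposition \ref{barrier}-i), we get
\begin{equation}\label{g1}
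 \Big|\int\tr(H\,dU)\Big|\lesssim\eta+\Delta .
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{out}, \eqref{deficit} and Proposition \ref{barrier}-ii),
\begin{equation}\label{g2}
 \Big|\int_{\Sigma^c}\tr(H\,dU)\Big|\lesssim\av U(\Sigma^c)^{1/2}\Big(\int|H|^2d\vol\Big)^{1/2}\lesssim\Delta^{1/2}.
\end{equation}
Let $H^j$ be the $\vol$-average of $H$ over $\cB^j$, and let $R_j=P_j-\av{P_j}I$. By Proposition \ref{barrier}-iii),
\begin{equation}\label{g3}
 \int_\Sigma\tr(H\,dU)=\sum_j\av{P_j}\tr H^j+\sum_j\tr(H^jR_j)+O(\theta+\eta).
\end{equation}
Lemma \ref{whit} and Proposition \ref{barrier}-ii) give
\[
 \sum_j\av{P_j}|H^j|^2\le\sum_j\frac{m(\cB^j)}{\vol(\cB^j)}\int_{\cB^j}|H|^2d\vol\lesssim\theta^{-Q}.
\]
Hence, by the stability estimate \eqref{stab} and by \eqref{deficit},
\begin{equation}\label{g4}
 \sum_j|H^j||R_j|\lesssim\sum_j|H^j|\av{P_j}^{1/2}\big(\av{P_j}-\Phi(P_j)\big)^{1/2}\lesssim\theta^{-Q/2}\Delta^{1/2}.
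\end{equation}
Combining \eqref{g1}--\eqref{g4}, we find
\[
 \sum_j\av{P_j}\tr H^j\lesssim\theta+\eta+\theta^{-Q/2}\Delta^{1/2},
\]
uniformly in $J$. We let $J\to\infty$. Proposition \ref{barrier}-iv) and Fatou's lemma yield
\[
 \tfrac34(1-\Delta)\le C\big(\theta+\eta+\theta^{-Q/2}\Delta^{1/2}\big),\qquad C=C(d,s).
\]
Choose $\theta$ and $\eta$ so small that $C(\theta+\eta)\le1/4$. Then $\Delta$ is bounded below by a positive constant depending only on $d$ and $s$.
\end{proof}

From now on $\eta$, $\theta$, $\gamma$ and $\eps_0$ are fixed. Only $\eps_0$ depends on the vector fields.

\section{Proof of Theorem \ref{main2}-i)}\label{iter}

Let $\Theta^g_U$ be the density of $\av U$ with respect to $\vol^g$. We set it equal to $+\infty$ on a null set that carries the singular part of $\av U$. For $\lambda>0$ define
\[
 \omega(\lambda)=\sup\,\Phi(U)\big(\{\Theta_U^g>\lambda\}\big),
\]
where the supremum is over all flat $g$ and all $g$-admissible triples with $\|\bU\|\le1$. The function $\omega$ is non-increasing and bounded by one. By homogeneity,
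\begin{equation}\label{hom}
 \Phi(U)\big(\{\Theta^g_U>\lambda\nn\}\big)\le\nn\,\omega(\lambda)\qquad\text{whenever }\|\bU\|\le\nn .
\end{equation}
The next lemma replaces the factor $\nn$ on the right by, essentially, $\Phi$ of the total mass.

\begin{lemma}[\bf Renormalization]\label{renorm}
For every $\beta\in(0,1)$ there is $L=L(\beta,d,s)$ with the following property. Let $g$ be flat, let $(V,b,\nu)$ be $g$-admissible, and let $0<r\le1$ and $\nn>0$ satisfy
\[
 \av V(O)+r|b|(O)+r^2|\nu|(O)\le\nn .
\]
Then, for every $\lambda>0$,
\[
 \Phi(V)\big(\{\Theta^g_V>L\lambda\nn r^{-Q}\}\big)\le\big(\Phi(V(O))+\beta\nn\big)\,\omega(\lambda).
\]
\end{lemma}

\begin{proof}
Let $P=V(O)$ and $P_\tau=P+\tau\nn I$. Since $\av P\le\nn$ and $\Phi$ is continuous and homogeneous, we can choose $\tau=\tau(\beta,d)\in(0,1)$ such that $\Phi(P_\tau)\le\Phi(P)+\beta\nn/2$. Set
\[
 h=\diag(h_0,S)=\big(P_\tau/\Phi(P_\tau)\big)^{1/2}.
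\]
Then $\det h=1$. The eigenvalues of $P_\tau$ lie in $[\tau\nn,(d+2)\nn]$, so $h$ belongs to a compact subset of $\mathcal G$ that depends only on $\beta$ and $d$.

For $\sigma\in(0,1)$ let $g'=\sigma r\,gh$. We apply \eqref{change} with $\sigma rh$ and multiply by $(\sigma r)^2$. This shows that
\[
 \bV'=(V',b',\nu')=\big(h^{-1}Vh^{-1},\ \sigma rS^{-1}b,\ \sigma^2r^2\nu\big)
\]
is $g'$-admissible. We have $\Phi(V')=\Phi(V)$ and
\[
 \av{V'}(O)=\Phi(P_\tau)\av{P_\tau^{-1}P}\le\Phi(P_\tau).
\]
Choose $\sigma=\sigma(\beta,d,s)$ so small that $\sigma\eps(h)\le1$ and $\sigma(1+|h^{-1}|)\le\beta/2$. Then $g'$ is flat, by \eqref{epsg}, and
\[
 \|\bV'\|\le\nn':=\Phi(P)+\beta\nn\le2\nn .
\]
By \eqref{volg}, $\Theta^{g'}_{V'}\ge c\,r^Q\,\Theta^g_V$ with $c=c(\beta,d,s)>0$. Take $L=2/c$. The set in the statement is then contained in $\{\Theta^{g'}_{V'}>\lambda\nn'\}$, and \eqref{hom} applied to $\bV'$ concludes the proof.
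\end{proof}

\begin{proposition}\label{decay}
There is $\alpha=\alpha(d,s)>0$ such that $\omega(\lambda)\lesssim\lambda^{-\alpha}$ for $\lambda\ge1$.
\end{proposition}

\begin{proof}
Let $g$ be flat and let $\bU$ be $g$-admissible with $\|\bU\|\le1$. We use the decomposition of Section \ref{gapsec}, discarding the indices for which $m(\cB^j)=0$. By \eqref{loc} and Lemma \ref{whit}, $\chi_jU$ is the first component of a $g$-admissible triple that satisfies the hypothesis of Lemma \ref{renorm} with $r=r_j$ and $\nn=\nn_j:=C_1m(\cB^j)$. Moreover,
\[
 \sum_j\nn_j\le C_1N_0,\qquad\nn_jr_j^{-Q}\le C_2,
\]
where $C_1$ and $C_2$ depend only on $d$ and $s$.

Choose $\beta\in(0,1/N_0)$ so small that
\[
 \frac{1-\gamma+C_1N_0\beta}{1-N_0\beta}\le1-\frac\gamma2,
\]
and let $L$ be given by Lemma \ref{renorm}. Then fix $L_1\ge\max\{2,LC_2/\beta\}$ larger than the constant in \eqref{out}. For $\lambda\ge1$, the set $\{\Theta^g_U>L_1\lambda\}$ is contained in $\Sigma$, up to a $\av U$-null set. At each point of $\Sigma$ we have
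\[
 \sum_j\chi_j\one_{\{\chi_j\ge\beta\}}\ge1-N_0\beta .
\]
Since $\Phi(\chi_jU)=\chi_j\Phi(U)$ and $\Theta^g_{\chi_jU}=\chi_j\Theta_U^g$, Lemma \ref{renorm} and Proposition \ref{gap} give
\begin{align*}
 (1-N_0\beta)\,\Phi(U)\big(\{\Theta_U^g>L_1\lambda\}\big)
 &\le\sum_j\Phi(\chi_jU)\big(\{\Theta^g_{\chi_jU}>\beta L_1\lambda\}\big)\\
 &\le\sum_j\big(\Phi(P_j)+\beta\nn_j\big)\omega(\lambda)\\
 &\le(1-\gamma+C_1N_0\beta)\,\omega(\lambda).
\end{align*}
Taking the supremum, we obtain $\omega(L_1\lambda)\le(1-\gamma/2)\,\omega(\lambda)$. The claim follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}-i)]
The element $g=\eps_0I$ is flat, and $\vol^g$ is comparable with Lebesgue measure on $K$. By \eqref{change} and homogeneity, we may suppose that $\bU$ is $g$-admissible with $\|\bU\|\le1$. Proposition \ref{decay} shows that $\Phi(U)$ does not charge $\{\Theta_U^g=\infty\}$. So $\Phi(U)$ is absolutely continuous, and its density $w$ with respect to $\vol^g$ satisfies $w\le\Theta^g_U$. Hence
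\[
 \int w^{1+\alpha/2}d\vol^g\le\int(\Theta^g_U)^{\alpha/2}\,d\Phi(U)\le\frac\alpha2\int_0^\infty\lambda^{\alpha/2-1}\omega(\lambda)\,d\lambda\lesssim1 .
\]
This is the statement for $p=p_0:=1+2/\alpha$. Larger values of $p$ follow from H\"older's inequality.
\end{proof}

\section{Krylov's estimate and maximum principles}\label{maxp}

We now drop Assumption \ref{ass}.

\subsection{Proof of Theorem \ref{main2}-ii)}

We may suppose that the expectation on the right-hand side is finite. The local martingales in the statement are then dominated by integrable random variables, so they are uniformly integrable martingales. For Borel sets $E\subseteq O$ let
\[
 U(E)=\E\int_0^\tau A_t\one_E(x_t)\,dt,\qquad b(E)=\E\int_0^\tau b_t\one_E(x_t)\,dt,
\]
and let $\nu$ be the law of $x_0$ minus the law of $x_\tau$. By optional stopping, $(U,b,\nu)$ is admissible. Its norm is at most $2+\E\int_0^\tau(\tr A_t+|b_t|)dt$. By \eqref{largest},
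\[
 \E\int_0^\tau\Phi(A_t)\one_E(x_t)\,dt\le\Phi(U)(E).
\]
The conclusion follows from part i) and H\"older's inequality.\qed

\subsection{Proof of Theorem \ref{main2}-iii) and iv)}

We include a first order term, which is needed for Theorem \ref{main1}. For an $\R^d$-valued function $b$, set
\[
 \cH_bu=\cH u+\diag(b\cdot\nabla_Xu,0).
\]
Let $\Omega'\subset K$ be open. Let $u$ and $\psi$ be of class $C^2$, and $b$ smooth, in a neighbourhood of $\overline{\Omega'}$. Suppose that $|b|\le\Lambda$ and $\cH_b\psi\ge I$ there. We claim that
\begin{equation}\label{abp}
 u(x)\le\sup_{\partial\Omega'}u+C\big(1+(1+\Lambda)\osc\psi\big)\|\Phi(-\cH_bu)\|_{L^p(\Omega')},\qquad x\in\Omega',
\end{equation}
where $C$ depends only on the vector fields, $K$ and $p$.

Let $P=-\cH_bu$ and $f=(d+1)\Phi(P)+\epsilon$, with $\epsilon>0$. Both are continuous. For each $x$ there is a positive definite $A\in\Sy$ such that
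\begin{equation}\label{select}
 \tr(AP(x))<\Phi(A)f(x).
\end{equation}
Indeed, if $P(x)$ has a negative eigenvalue, we can make the left-hand side negative. If $P(x)\ge0$, we take $A=(P(x)+\delta I)^{-1}$. Then
\[
 \tr(AP(x))\le d+1=(d+1)\Phi(A)\Phi(P(x)+\delta I),
\]
which gives \eqref{select} for small $\delta$. Condition \eqref{select} is open in $x$, and convex in $A$ because $\Phi$ is concave. By a partition of unity, it is satisfied by a smooth positive definite function $A(x)=\diag(a_0(x),a(x))$ near $\overline{\Omega'}$.

The operator $\tr(A\cH_b)$ is a sum of squares of smooth vector fields plus a smooth drift. Let $x_t$ be the diffusion that it generates, started at $x$, and let $\tau$ be its exit time from $\Omega'$. It\^o's formula applied to $\psi$ gives
\[
 \E\int_0^\tau\tr A(x_t)\,dt\le\osc\psi,
\]
so that $\tau$ is finite. It\^o's formula applied to $u$ gives
\begin{equation}\label{dynkin}
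 u(x)=\E u(x_\tau)+\E\int_0^\tau\tr(AP)(x_t)\,dt\le\E u(x_\tau)+\E\int_0^\tau(\Phi(A)f)(x_t)\,dt .
\end{equation}
We apply part ii) with $A_t=A(x_t)$, $b_t=(a_0b)(x_t)$ and the function $f\one_{\Omega'}$, and let $\epsilon\to0$. This proves \eqref{abp}. Part iii) follows by taking $b=0$ and exhausting $\Omega$ by sets $\Omega'\Subset\Omega$.

For iv), apply the same selection to the $d\times d$ matrix $P=-\nabla_X^2u$, with $\det^{1/d}$ in place of $\Phi$. We obtain a smooth $a>0$ such that
\[
 \tr(aP)\le(\det a)^{1/d}f,\qquad f=d\,(\det P)^{1/d}\one_{\{P>0\}}+\epsilon .
\]
Let $A=\diag((\det a)^{1/d},a)$. Then $\Phi(A)=(\det a)^{1/d}$ and $\tr A\le2\tr a$. Since $X_0=0$, we also have $\tr(A\cH)=\tr(a\nabla_X^2)$. The rest of the argument is unchanged.\qed

\subsection{Proof of Theorem \ref{main1}}

Take $X_0=-Y$ and $X_i=\partial_{x_i}$ for $1\le i\le d$. By the Cayley--Hamilton theorem, H\"ormander's condition holds with step $2N$. Since $d\le N$, we can choose $p_0$ depending only on $N$. If $C'=C'(B,\Omega,\Lambda)$ is large enough, the function $\psi=|x|^2/2-C't$ satisfies $\cH_b\psi\ge I$ on $\Omega$ whenever $|b|\le\Lambda$.

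Let $\Omega'\Subset\Omega$ be open, and suppose first that $u$ and $b$ are smooth. The time coordinate decreases along the diffusion in \eqref{dynkin}. Therefore the proof of \eqref{abp} gives
\begin{equation}\label{abp2}
 u(t,x)\le\sup_{\partial\Omega'\cap\{t'\le t\}}u+C\|\Phi(-\cH_bu)\|_{L^p(\Omega')},\qquad(t,x)\in\Omega',
\end{equation}
with $C$ independent of $\Omega'$.

In the general case, recall that the fields \eqref{fields} are left-invariant for the group law
\[
 (t,x)\bullet(t',x')=(t+t',e^{t'B}x+x').
\]
Let $\varphi_k$ be a smooth approximation of the identity, and set $u_k(z)=\int u(w\bullet z)\varphi_k(w)\,dw$. These functions are smooth near $\overline{\Omega'}$ and converge uniformly to $u$ there. By left invariance, $Yu_k$, $\nabla_du_k$ and $\nabla_d^2u_k$ converge in $L^p(\Omega')$. Take also smooth $b_k\to b$ a.e., with $|b_k|\le\Lambda$. Then $\cH_{b_k}u_k\to\cH_bu$ in $L^p(\Omega')$. Since $\Phi$ is continuous and $\Phi(P)\le|P|$, inequality \eqref{abp2} passes to the limit. Exhausting $\Omega$, we may replace $\Omega'$ by $\Omega$. For $b=0$ this yields \eqref{free}.

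It remains to use the equation. With $A=\diag(1,a)$ and $P=-\cH_bu$, inequality \eqref{sub} reads $\tr(AP)\le\Phi(A)f$. At a point where $P>0$, the left-hand side is positive, and so $\Phi(A)>0$. Then \eqref{dual} gives $(d+1)\Phi(P)\le f$. At the other points $\Phi(P)=0$. Thus $\Phi(-\cH_bu)\le f$ almost everywhere, and the theorem follows.\qed

\subsection{A local bound and the size of the exponent}

As an application, we bound subsolutions of degenerate kinetic equations locally. The result is a counterpart of Trudinger's estimate for elliptic equations \cite{Tr}.

\begin{corollary}
Let $p_0\le p<\infty$ and $0<q\le2p$, and let $\Omega'\Subset\Omega$ be bounded open subsets of $\R^{N+1}$. If $\det a>0$ a.e. and $u\in C^2(\Omega)$ satisfies $\cK_au\ge0$, then
\[
 \sup_{\Omega'}u_+^q\le C\int_\Omega\Lambda_a^p\,u_+^q\,dt\,dx,\qquad\Lambda_a:=\frac{1+\tr a}{(\det a)^{1/(d+1)}},
\]
where $C$ does not depend on $a$ or $u$.
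\end{corollary}

\begin{proof}
Let $k=6p/q\ge3$. Take $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on $\Omega'$, and set $w=\chi^ku_+^3$. By the Cauchy--Schwarz inequality for the form $a$,
\begin{align*}
 \cK_aw&\ge6\chi^ku_+\,a\nabla_du\cdot\nabla_du+6k\chi^{k-1}u_+^2\,a\nabla_du\cdot\nabla_d\chi+u_+^3\cK_a\chi^k\\
 &\ge-C(1+\tr a)\chi^{k-2}u_+^3=-C(1+\tr a)\,w^{1-2/k}u_+^{6/k}.
\end{align*}
We may assume that the integral in the statement is finite. Theorem \ref{main1} then gives
\[
 \sup w\le C(\sup w)^{1-2/k}\|\Lambda_au_+^{6/k}\|_{L^p(\Omega)},
\]
and the claim follows.
\end{proof}

\begin{remark}\label{lower}
For the Langevin system \eqref{Lang}, Theorem \ref{main2}-ii) fails if $p<(d+1)^2$. To see this, start from the origin and take $b=0$, $\sigma=\epsilon^{-1/2}I$ and $\tau=\epsilon$. Let $f$ be the indicator of $\{0\le t\le\epsilon,\ |v|\le1,\ |y|\le\epsilon\}$. The expectation on the right-hand side stays bounded as $\epsilon\to0$. By scaling, the left-hand side is a positive multiple of $\epsilon^{1/(d+1)}$, while $\|f\|_p$ is a multiple of $\epsilon^{(d+1)/p}$. Note that $(d+1)^2>2d+1=N+1$.
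\end{remark}

\appendix
\section{The function $\Phi$}\label{app}

Let $P\in\Sy$ be non-negative. The arithmetic-geometric mean inequality gives
\begin{equation}\label{dual}
 \Phi(P)=\inf\big\{\av{AP}:\ A\in\Sy,\ A>0,\ \det A=1\big\}.
\end{equation}
In particular, $\Phi$ is concave on the cone of non-negative matrices, $\Phi(P)\le\av P$, and $\Phi(A)\Phi(P)\le\av{AP}$ for $A\ge0$. We also have the stability estimate
\begin{equation}\label{stab}
 \big|P-\av PI\big|^2\le C(d)\,\av P\big(\av P-\Phi(P)\big).
\end{equation}
By homogeneity, it suffices to check this on the compact set $\{P\ge0,\ \av P=1\}$. There the continuous function $1-\Phi$ vanishes only at $I$, and near $I$ it equals $\tr\big((P-I)^2\big)/(2d+2)+O(|P-I|^3)$.

If $U$ is a finite measure with values in the non-negative matrices of $\Sy$, we define
\[
 \Phi(U)=\Phi\Big(\frac{dU}{d\av U}\Big)\av U .
\]
Then $\Phi(\chi U)=\chi\Phi(U)$ for $\chi\ge0$, and $\Phi(hUh^T)=\Phi(U)$ for $h\in\mathcal G$ with $\det h=1$. Finally, let $\mu$ be a non-negative measure. Restricting the infimum in \eqref{dual} to a countable dense set shows that
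\begin{equation}\label{largest}
 \mu\le\av{AU}\ \text{ for all $A>0$ in $\Sy$ with $\det A=1$}\quad\Longrightarrow\quad\mu\le\Phi(U).
\end{equation}

\end{document}
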